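\documentclass[11pt]{article}

\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{hyperref}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{remark}[defi]{Remark}

\DeclareMathOperator{\spa}{span}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\In}{In}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CC}{\mathcal{C}}
\providecommand{\keywords}[1]{\textbf{\textit{Keywords---}} #1}

\title{Balanced models for flag complexes and\\ Kalai's conjecture on Cohen-Macaulay face numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We prove Kalai's conjecture that the $f$-vector of a Cohen-Macaulay flag complex is the $f$-vector of a Cohen-Macaulay balanced complex.
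More generally, for every simplicial complex whose graph has no clique of size $r+1$, we construct an $r$-colorable complex with the same $f$-vector, the same Betti numbers and at least the same depth, and we characterize these data numerically.
This contains the theorem of Frohmader on face numbers of flag complexes and its extension to top homology by Chong and Nevo.
The main tool is a colored Macaulay theorem for graded algebras that carry no multigrading.
Together with the Lefschetz property, it also shows that the $g$-vector of a flag $(d-1)$-sphere with $d\ge3$ is the $f$-vector of a $(d-2)$-colorable complex.
\end{abstract}
\keywords{flag complex, balancedness, Stanley-Reisner ring, Cohen-Macaulay complex, Lefschetz property}

\section{Introduction}
A simplicial complex is \emph{$r$-colorable} if its graph is, and a $(d-1)$-dimensional complex is \emph{balanced} if it is $d$-colorable.
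Stanley~\cite{Sta79} observed that the Stanley-Reisner ring of a balanced complex has an Artinian reduction graded by the colors.
Much of what is known about face numbers of balanced complexes rests on this multigrading.
It leads to the theorem of Stanley and of Bj\"orner, Frankl and Stanley~\cite{BFS} that the $h$-vectors of $(d-1)$-dimensional balanced Cohen-Macaulay complexes are exactly the $f$-vectors of $d$-colorable complexes.
It also underlies the balanced generalized lower bound inequality of Juhnke-Kubitzke and Murai~\cite{JM} and the multigraded Lefschetz theorem of Oba~\cite{Oba}.

A complex is \emph{flag} if every clique of its graph is a face.
The graph of a $(d-1)$-dimensional flag complex has no clique of size $d+1$, but its chromatic number can be arbitrarily large, so no such multigrading is available.
Nevertheless, Eckhoff~\cite{Eck} and Kalai conjectured that every flag complex has the $f$-vector of a balanced complex, and Frohmader~\cite{Fro} proved this.
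Kalai further conjectured that the balanced complex can be taken to be Cohen-Macaulay whenever the flag complex is (see~\cite[p.~100]{Sta-book}).
Constantinescu and Varbaro~\cite{CV} studied this conjecture and proposed stronger forms of it.
Caviglia, Constantinescu and Varbaro~\cite{CCV} gave a partial answer: the $h$-vector of a Cohen-Macaulay flag complex is the $f$-vector of some simplicial complex.
Their result does not bound the number of colors by $d$, which is what the conjecture requires.
We prove the conjecture.

\begin{theorem}\label{thm:kalai}
Let $\Delta$ be a $(d-1)$-dimensional flag complex that is Cohen-Macaulay over some field.
Then the $h$-vector of $\Delta$ is the $f$-vector of a $d$-colorable complex, and the $f$-vector of $\Delta$ is the $f$-vector of a shellable balanced complex.
\end{theorem}
\noindent
For example, take $d=3$ and $h=(1,10,6,4)$, so that $f=(1,13,29,21)$.
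These numbers satisfy the conditions of both~\cite{Fro} and~\cite{CCV}.
Theorem~\ref{thm:kalai} excludes them, since four triangles on six edges form a clique of size $4$.

Theorem~\ref{thm:kalai} is one case of a statement about arbitrary complexes.
We call a complex \emph{$K_{r+1}$-free} if its graph has no clique of size $r+1$.
This class contains all $r$-colorable complexes and all $(r-1)$-dimensional flag complexes.

\begin{theorem}\label{thm:model}
Let $\kk$ be a field and let $\Delta$ be a $K_{r+1}$-free simplicial complex.
Then there is an $r$-colorable complex $\Gamma$ with
\[
f(\Gamma)=f(\Delta),\qquad
\widetilde\beta_i(\Gamma;\kk)=\widetilde\beta_i(\Delta;\kk)\ \text{ for all } i,\qquad
\depth\kk[\Gamma]\ge\depth\kk[\Delta].
\]
In particular, if $\Delta$ is flag, then $\Gamma$ can be taken to be balanced.
\end{theorem}
\noindent
For flag complexes, the first equality alone is Frohmader's theorem.
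Chong and Nevo~\cite{CN} showed that one can also arrange that the top Betti number does not decrease.

In fact we determine which face numbers and Betti numbers occur.
Consider the monomials in $e$ unrestricted variables and infinitely many variables of each of $r$ colors that have degree at most one in each color.
Let $\partial^{r,e}_k(N)$ be the least possible number of degree $k-1$ divisors of a set of $N$ such monomials of degree $k$.
This number is attained by an explicit initial segment (see Section 3).
A sequence $(h_0,h_1,\ldots)$ of nonnegative integers is an \emph{$(r,e)$-sequence} if $h_0=1$ and $\partial_k^{r,e}(h_k)\le h_{k-1}$ for all $k\ge1$.

\begin{theorem}\label{thm:numerical}
Let $\kk$ be a field and let $1\le d\le r$.
Let $f=(f_{-1},f_0,\ldots,f_{r-1})$ and $\beta=(\beta_0,\ldots,\beta_{r-1})$ be nonnegative integer vectors with $f_{-1}=1$.
Define $h_0,\ldots,h_d$ and $\rho_1,\ldots,\rho_{r+1}$ by
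\[
\sum_{i=0}^d h_it^i=\sum_{i=0}^d f_{i-1}t^i(1-t)^{d-i},\qquad
\rho_k=\sum_{j=k}^r(-1)^{j-k}(f_{j-1}-\beta_{j-1}).
\]
Then the following are equivalent.
\begin{itemize}
\item[(i)] Some $K_{r+1}$-free complex has $f$-vector $f$, reduced Betti numbers $\beta$ and depth at least $d$ over $\kk$.
\item[(ii)] Some $r$-colorable complex has these properties.
\item[(iii)] We have $\rho_1=1$ and $\beta_i=0$ for $i<d-1$, the vector $(h_0,\ldots,h_d)$ is an $(r,r-d)$-sequence, and
\[
\partial_k^{r,r-k+1}(f_{k-1})\le\rho_k\qquad\text{for } d<k\le r.
\]
\end{itemize}
\end{theorem}
\noindent
When $r$ is at least the number of vertices, the condition on cliques is vacuous.
Theorem~\ref{thm:numerical} thus extends both Stanley's characterization of the $h$-vectors of Cohen-Macaulay complexes~\cite[Section II.3]{Sta-book} and the characterization of the pairs $(f,\beta)$ by Bj\"orner and Kalai~\cite{BK}.

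Our proof follows Frohmader's idea of choosing an extremal vertex and removing its non-neighbors one at a time.
Removing vertices from a complex destroys the Cohen-Macaulay property, so we remove them from an Artinian reduction instead.
The pieces that appear no longer come from complexes, and for this reason we prove a bound for \emph{all} graded quotients of the reduction (Theorem~\ref{thm:algebra}).
The same generality gives the statement on Betti numbers.
It also lets us divide by a Lefschetz element, which yields the following restrictions on $g$-vectors.

\begin{theorem}\label{thm:g}
Let $\Delta$ be a homology $(d-1)$-sphere over $\mathbb{F}_2$ with $d\ge3$.
\begin{itemize}
\item[(i)] If $\Delta$ is $K_{r+1}$-free with $r\ge d+1$, then $g(\Delta)$ is an $(r,r-d-1)$-sequence.
\item[(ii)] If $\Delta$ is flag, then $g(\Delta)$ is the $f$-vector of a $(d-2)$-colorable complex.
\end{itemize}
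\end{theorem}
\noindent
The number of colors in (ii) is best possible.
We also obtain an upper bound theorem for $h$-vectors (Corollary~\ref{cor:ubt}) and a version for manifolds (Theorem~\ref{thm:manifold}).

Section 2 fixes notation, and Section 3 collects the facts on shadows that we need.
The bound on Hilbert functions is proved in Section 4.
Section 5 turns multicomplexes into shellable colored complexes and proves Theorem~\ref{thm:kalai}.
Theorems~\ref{thm:model} and~\ref{thm:numerical} are proved in Section 6, and Section 7 treats manifolds and spheres.

\section{Preliminaries}
The facts stated in this section without a citation can be found in~\cite{Sta-book}.

\subsection{Simplicial complexes}
Simplicial complexes are finite, and we write $[n]=\{1,\ldots,n\}$.
The \emph{$f$-vector} of $\Delta$ is $f(\Delta)=(f_{-1},f_0,\ldots)$, where $f_{k-1}$ counts the faces of size $k$.
We identify sequences that differ by trailing zeros.
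If $\dim\Delta=d-1$, the \emph{$h$-vector} is given by $\sum_i h_it^i=\sum_i f_{i-1}t^i(1-t)^{d-i}$, and the \emph{$g$-vector} is $(1,h_1-h_0,\ldots,h_{\lfloor d/2\rfloor}-h_{\lfloor d/2\rfloor-1})$.
The link of a face $\sigma$ is denoted by $\lk_\sigma\Delta$.

A \emph{shelling} of a pure complex is an ordering of its facets in which each facet $F$ has a subset $R(F)$, its \emph{restriction}, with the following property: a subset of $F$ lies in no earlier facet if and only if it contains $R(F)$.
In this case $h_j$ is the number of facets with $|R(F)|=j$.

\subsection{Stanley-Reisner ring}
By a \emph{graded algebra} we mean a quotient $A=\bigoplus_jA_j$ of a polynomial ring over $\kk$, in finitely many variables of degree one, by a proper homogeneous ideal.
Its \emph{Hilbert function} is $(\dim A_0,\dim A_1,\ldots)$.
For a complex $\Delta$ on $[n]$, the Stanley-Reisner ring is $\kk[\Delta]=\kk[x_1,\ldots,x_n]/(x_\tau:\tau\notin\Delta)$, where $x_\tau=\prod_{v\in\tau}x_v$.

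Extending the field changes neither depth nor Betti numbers, so we assume that $\kk$ is infinite.
Linear forms $\theta_i=\sum_vp_{i,v}x_v$ are \emph{in general position} if all minors of the matrix $(p_{i,v})$ are nonzero.
If $\dim\Delta=d-1$, then $d$ forms in general position are a system of parameters for $\kk[\Delta]$.
The quotient by them is an \emph{Artinian reduction} of $\kk[\Delta]$.

\subsection{Homological properties}
We write $\widetilde\beta_i=\dim\widetilde H_i(\Delta;\kk)$.
A $(d-1)$-dimensional complex $\Delta$ is \emph{Cohen-Macaulay} over $\kk$ if $\depth\kk[\Delta]=d$.
Then every Artinian reduction has Hilbert function $h(\Delta)$, and
\begin{equation}\label{eq:CM}
\widetilde\beta_i=0\quad\text{for } i<d-1,\qquad \widetilde\beta_{d-1}=h_d.
\end{equation}
Shellable complexes are Cohen-Macaulay over every field.
For an arbitrary complex, $\depth\kk[\Delta]\ge d$ holds if and only if $\dim\Delta\ge d-1$ and the $(d-1)$-skeleton of $\Delta$ is Cohen-Macaulay~\cite{Smi}.

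A $(d-1)$-dimensional complex is a \emph{homology manifold} over $\kk$ if the link of each nonempty face $\sigma$ has the $\kk$-homology of a sphere of dimension $d-1-|\sigma|$.
It is a \emph{homology sphere} if this also holds for $\sigma=\emptyset$.

\section{Macaulay's theorem for colored multicomplexes}
For $r\ge1$, the \emph{color} of a positive integer $v$ is the number $\kappa(v)\in[r]$ congruent to $v$ modulo $r$.
Let $\CC^r$ be the family of sets of positive integers with pairwise distinct colors, and put $\CC^0=\{\emptyset\}$.
For $r,e\ge0$, consider the set of monomials
\[
\M^{r,e}=\{y_\tau z_1^{b_1}\cdots z_e^{b_e}:\ \tau\in\CC^r,\ b_1,\ldots,b_e\ge0\},\qquad y_\tau=\prod_{v\in\tau}y_v.
\]
For a set $X$ of monomials, $X_k$ denotes its part of degree $k$.
The \emph{shadow} $\Sh X$ consists of the monomials $u/x$, where $u\in X$ and $x$ is a variable dividing $u$.
A \emph{multicomplex} is a set $X$ with $\Sh X\subseteq X$.

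Order the variables by $z_e\prec\cdots\prec z_1\prec y_1\prec y_2\prec\cdots$.
For monomials $w\neq u$, possibly of different degrees, write $w\prec u$ if the largest variable whose exponents in $w$ and $u$ differ has the smaller exponent in $w$.
Let $\In_k(N)$ be the set of the first $N$ elements of $\M^{r,e}_k$, which we call an \emph{initial segment}.
Put
\[
\partial_k^{r,e}(N)=|\Sh\In_k(N)|,
\]
with the value $\infty$ if $|\M_k^{r,e}|<N$.
By Theorem~\ref{thm:shadow} below, this agrees with the definition in Section 1.
We call $X\subseteq\M^{r,e}$ \emph{compressed} if, together with $u$, it contains every $w\in\M^{r,e}$ with $w\prec u$ and $\deg w\le\deg u$.
A compressed set is a multicomplex, since the proper divisors of a monomial precede it.

\begin{lemma}\label{lem:initial}
The shadow of an initial segment is an initial segment.
A multicomplex in $\M^{r,e}$ that is an initial segment in each degree is compressed.
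\end{lemma}
\begin{proof}
Let $w\prec u$ be elements of $\M^{r,e}$ with $\deg w<\deg u$.
We claim that there is a variable $x$ with $xw\in\M^{r,e}$ and $xw\preceq u$.
If $e>0$, take $x=z_e$, since $z_ew$ is the immediate successor of $w$.

If $e=0$, write $w=y_\tau$ and $u=y_\sigma$, and let $i\in\sigma$ be the largest element of the symmetric difference of $\sigma$ and $\tau$.
Since $|\sigma|>|\tau|$, some $j\in\sigma$ has a color that does not occur in $\tau$, and necessarily $j\le i$.
If some such $j$ is smaller than $i$, take $x=y_j$.
Otherwise $\tau$ and $\sigma\setminus\{i\}$ have the same set of colors, and we take $x=y_{\kappa(i)}$.
If $i>r$, then $\kappa(i)<i$ and so $xw\prec u$.
If $i\le r$, then the integers below $i$ are determined by their colors, so $\tau=\sigma\setminus\{i\}$ and $xw=u$.

Applying the claim repeatedly, we find that $w$ divides some $u'\preceq u$ in $\M^{r,e}$ with $\deg u'=\deg u$.
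Both statements follow.
\end{proof}

The next theorem is due to Frankl, F\"uredi and Kalai~\cite{FFK} for $e=0$, and to Macaulay for $r=0$.
The general case follows from the first, because Macaulay's theorem survives the adjunction of a variable (Mermin and Peeva~\cite{MP}).
We include this step, as formula~(\ref{eq:stable}) is needed again in Section 6.

\begin{theorem}\label{thm:shadow}
For $k\ge1$, every finite set $X\subseteq\M^{r,e}_k$ satisfies $|\Sh X|\ge\partial_k^{r,e}(|X|)$.
\end{theorem}
\begin{proof}
We use induction on $e$, starting from~\cite{FFK}.
Let $e>0$ and $z=z_e$.
Setting $z=1$ is an order preserving bijection from $\M^{r,e}_k$ to the set of elements of $\M^{r,e-1}$ of degree at most $k$.
Denote the image of $X$ by $\overline X$, and call $X$ \emph{stable} if $\overline X$ is a multicomplex.
Initial segments are stable.
If $X$ is stable, then $zw\in X$ for every $w\in\Sh X$, so
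\begin{equation}\label{eq:stable}
|\Sh X|=|\{u\in X: z\text{ divides }u\}|=|X|-|\overline X_k|.
\end{equation}

We first reduce to stable sets.
Fix a variable $x\ne z$ and write $X=\bigsqcup_w wX(w)$, where $w$ ranges over the monomials free of $x$ and $z$, and $X(w)$ is a set of monomials in $x$ and $z$.
Replace each $X(w)$ by equally many monomials of the same degree with the smallest possible exponents of $x$.
The new set lies in $\M_k^{r,e}$.
We have
\[
(\Sh X)(w)=\Sh(X(w))\cup\bigcup_{x'\ne x,z}X(wx').
\]
A set of $n$ monomials of degree $s$ in two variables has a shadow of size at least $\min\{n,s\}$, with equality after the replacement.
So none of the sets on the right grows in size, and they become nested.
Hence $|\Sh X|$ does not increase.
Each replacement that changes $X$ increases the sum of the exponents of $z$, so after finitely many steps $X$ is stable.

Now let $X$ be stable and let $I=\In_k(|X|)$.
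Replace each $\overline X_j$ by the initial segment of $\M_j^{r,e-1}$ of the same size.
By induction and Lemma~\ref{lem:initial}, the resulting set $Y$ is compressed.
If $|\overline X_k|>|\overline I_k|$, then $Y$ contains a monomial $u$ of degree $k$ outside $\overline I$.
All elements of $\overline I$ precede $u$, so $Y\supseteq\overline I\cup\{u\}$, which contradicts $|Y|=|I|$.
Thus $|\overline X_k|\le|\overline I_k|$, and (\ref{eq:stable}) gives $|\Sh X|\ge|\Sh I|$.
\end{proof}

Lemma~\ref{lem:initial} and Theorem~\ref{thm:shadow} immediately give the following.
\begin{corollary}\label{cor:sequence}
A sequence $(h_k)$ with $h_0=1$ is an $(r,e)$-sequence if and only if there is a multicomplex $X\subseteq\M^{r,e}$ with $|X_k|=h_k$ for all $k$.
In this case $\bigcup_k\In_k(h_k)$ is compressed.
In particular, the $(r,0)$-sequences are the $f$-vectors of $r$-colorable complexes.
\end{corollary}

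\section{Artinian reductions and the clique number}
Let $G$ be a finite graph and let $A$ be a graded algebra.
A \emph{$G$-system} in $A$ is a family $(x_v)_{v\in V(G)}$ of elements of $A_1$ such that $x_ux_v=0$ whenever $u$ and $v$ are distinct and nonadjacent.
These elements need not be linearly independent, and they need not span $A_1$.
For a vertex $v$, put
\[
A^v=A/(x_u:\ u\ne v,\ u\text{ is not adjacent to }v).
\]
The following lemma is the main step.
It is an algebraic version of the argument of Frohmader~\cite{Fro}.

\begin{lemma}\label{lem:step}
Let $r\ge1$ and $e\ge0$.
Let $A$ be a graded algebra with a $G$-system, where $G$ has at least one vertex.
Suppose that, for each vertex $v$, the Hilbert function of every nonzero graded quotient of $A^v$ is an $(r-1,e)$-sequence.
Then the Hilbert function of every nonzero graded quotient of $A$ is an $(r,e)$-sequence.
\end{lemma}
\begin{proof}
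If $B$ is a quotient of $A$, then $B^v$ is a quotient of $A^v$.
So the hypothesis passes to quotients, and it suffices to treat $A$ itself.
The inequality $\partial_1^{r,e}(\dim A_1)\le1$ holds because $\M_1^{r,e}$ is infinite.
Fix $k\ge1$.
We have to show that
\begin{equation}\label{eq:goal}
\partial^{r,e}_{k+1}(\dim A_{k+1})\le\dim A_k.
\end{equation}

Choose a vertex $v$ for which $\dim A^v_k$ is largest, and let $u_1,\ldots,u_s$ be the vertices other than $v$ that are not adjacent to $v$.
Put $J_0=0$ and $J_i=(x_{u_1},\ldots,x_{u_i})\subseteq A$, and define
\[
B^0=A/J_s=A^v,\qquad B^i=A/(J_{i-1}:x_{u_i})\quad\text{for } i=1,\ldots,s.
\]
Multiplication by $x_{u_i}$ identifies $B^i_{j-1}$ with $(J_i/J_{i-1})_j$.
Hence
\begin{equation}\label{eq:filtration}
\dim A_j=\dim B^0_j+\sum_{i=1}^s\dim B^i_{j-1}\qquad\text{for } j\ge1.
\end{equation}
For $i\ge1$, the ideal $(J_{i-1}:x_{u_i})$ contains $x_u$ for every $u\neq u_i$ not adjacent to $u_i$.
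So $B^i$ is a quotient of $A^{u_i}$, possibly zero.
By the choice of $v$,
\begin{equation}\label{eq:dominate}
\dim B^i_k\le\dim A^{u_i}_k\le\dim A^v_k=\dim B^0_k.
\end{equation}

For $0\le i\le s$, let $X^i_j$ be the initial segment of $\M^{r-1,e}_j$ of size $\dim B^i_j$.
By the hypothesis and Corollary~\ref{cor:sequence}, these segments exist and $\Sh X^i_j\subseteq X^i_{j-1}$.
By (\ref{eq:dominate}), we also have $X^i_k\subseteq X^0_k$.
Take new variables $w_1,\ldots,w_s$ and put
\[
Y_j=X^0_j\sqcup\bigsqcup_{i=1}^s w_iX^i_{j-1}\qquad\text{for } j=k,k+1.
\]
Then $|Y_j|=\dim A_j$ by (\ref{eq:filtration}), and
\[
\Sh Y_{k+1}=\Sh X^0_{k+1}\cup\bigcup_{i=1}^s\left(X^i_k\cup w_i\Sh X^i_k\right)\subseteq Y_k.
\]
Keep the colors $1,\ldots,r-1$ of the $y$-variables, and give every $w_i$ the color $r$.
Each monomial of $Y_{k+1}$ has degree at most one in each color.
So, after renaming the variables, $Y_{k+1}$ is a subset of $\M^{r,e}_{k+1}$.
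Theorem~\ref{thm:shadow} now gives (\ref{eq:goal}).
\end{proof}

\begin{theorem}\label{thm:algebra}
Let $r,e\ge0$, let $G$ be a graph with no clique of size $r+1$, and let $A$ be a graded algebra with a $G$-system.
Suppose that
\begin{equation}\label{eq:codim}
\dim\left(A_1/\spa\{x_u:u\notin\sigma\}\right)\le e
\end{equation}
for every clique $\sigma$ of $G$, including the empty one.
Then the Hilbert function of $A$ is an $(r,e)$-sequence.
\end{theorem}
\begin{proof}
Suppose first that $G$ has no vertices, which is the case when $r=0$.
Then $\dim A_1\le e$, so $A$ is a quotient of $\kk[z_1,\ldots,z_e]$.
Its standard monomials with respect to a term order form a multicomplex in $\M^{r,e}$, and Corollary~\ref{cor:sequence} applies.

Otherwise we use induction on $r$.
Let $v$ be a vertex and let $G_v$ be the subgraph induced on the neighbors of $v$.
This graph has no clique of size $r$, and $(x_u)_{u\in V(G_v)}$ is a $G_v$-system in $A^v$.
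If $\sigma$ is a clique of $G_v$, then $\sigma\cup\{v\}$ is a clique of $G$, and
\[
A^v_1/\spa\{x_u:u\in V(G_v)\setminus\sigma\}\cong A_1/\spa\{x_u:u\in V(G)\setminus(\sigma\cup\{v\})\}.
\]
So (\ref{eq:codim}) holds for $A^v$ and $G_v$, and hence for all quotients of $A^v$.
By induction the hypothesis of Lemma~\ref{lem:step} is satisfied, and the lemma completes the proof.
\end{proof}

\begin{corollary}\label{cor:quotient}
Let $\Delta$ be a $K_{r+1}$-free complex, let $0\le d\le r$, and let $\theta_1,\ldots,\theta_d$ be linear forms in general position.
Then the Hilbert function of every nonzero graded quotient of $\kk[\Delta]/(\theta_1,\ldots,\theta_d)$ is an $(r,r-d)$-sequence.
\end{corollary}
\begin{proof}
Let $G$ be the graph of $\Delta$.
The variables form a $G$-system in any such quotient $A$.
For a clique $\sigma$, the space in (\ref{eq:codim}) is spanned by the $|\sigma|$ variables of $\sigma$.
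They satisfy the relations $\sum_{v\in\sigma}p_{i,v}x_v=0$ for $i\in[d]$, and these relations have rank $\min\{|\sigma|,d\}$.
So the space has dimension at most $\max\{|\sigma|-d,0\}\le r-d$.
\end{proof}

\section{From multicomplexes to colored complexes}
In this section we shell the complexes associated with compressed sets.
Constructions of this kind go back to Stanley (see~\cite[Section II.3]{Sta-book}), and colored versions appear in~\cite{BFS,BN}.
We need a form in which faces of different sizes can be compared.

Fix $1\le k\le r$, and let $\CC^r_k$ be the family of sets of size $k$ in $\CC^r$.
Write $F'\prec F$ if the largest element of the symmetric difference lies in $F$.
For $F\in\CC^r$, define
\[
t(F)=\min\left([r+1]\setminus\kappa(F)\right),\qquad R(F)=\{v\in F:v\ge t(F)\}.
\]
Thus $t(F)$ is the first color missing from $F$, or $r+1$ if no color is missing.
We call $|R(F)|$ the \emph{index} of $F$.
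A family $\mathcal F\subseteq\CC^r_k$ is \emph{compressed} if, together with $F$, it contains every $F'\prec F$ in $\CC^r_k$ whose index is at most that of $F$.

For $a\in[r]$, let $m_F(a)$ be the number of colors greater than $a$ that are missing from $F$.
Put
\[
\mu(F)=\prod_{v\in F,\ v>r}y_{v-r}\prod_{a\in F,\ a\le r}z_{m_F(a)+1}.
\]

\begin{lemma}\label{lem:bijection}
Let $e=r-k$.
The map $\mu$ is an order preserving bijection from $\CC^r_k$ to $\M^{r,e+1}_k$, and the exponent of $z_{e+1}$ in $\mu(F)$ is $k-|R(F)|$.
Consequently, for every $(r,e)$-sequence $(h_0,\ldots,h_k)$, there is a compressed family in $\CC^r_k$ with exactly $h_j$ members of index $j$ for each $j$.
\end{lemma}
\begin{proof}
Both orders first compare the sets $\tau=F\setminus[r]$, so we may fix $\tau$.
Let $s=k-|\tau|$, and let $c_1<\cdots<c_{s+e}$ be the colors missing from $\tau$.
Then $F\cap[r]=\{c_{i_1},\ldots,c_{i_s}\}$ for an arbitrary choice of $i_1<\cdots<i_s$.
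Exactly $i_j-j$ of the $e$ colors missing from $F$ are smaller than $c_{i_j}$.
So $c_{i_j}$ contributes the $(i_j-j+1)$-th smallest of the variables $z_{e+1}\prec\cdots\prec z_1$.
This is the usual order preserving bijection from the $s$-subsets of $[s+e]$ to the $s$-multisets on $[e+1]$.
The elements that contribute $z_{e+1}$ are those smaller than $t(F)$, which gives the claim on the exponent.

After setting $z_{e+1}=1$, we obtain an order preserving bijection from $\CC^r_k$ to the elements of $\M^{r,e}$ of degree at most $k$, and it takes index to degree.
The last statement now follows from Corollary~\ref{cor:sequence}.
\end{proof}

\begin{lemma}\label{lem:shelling}
Let $\mathcal F\subseteq\CC^r_k$ be a finite nonempty compressed family.
\begin{itemize}
\item[(i)] If $F\in\mathcal F$ and $v\in R(F)$, then $F\setminus\{v\}$ is contained in some $F'\in\mathcal F$ with $F'\prec F$ and $|R(F')|<|R(F)|$.
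\item[(ii)] The order $\prec$ is a shelling of the complex generated by $\mathcal F$, with restrictions $R(F)$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $c=t(F\setminus\{v\})=\min\{t(F),\kappa(v)\}$ and $F'=(F\setminus\{v\})\cup\{c\}\in\CC_k^r$.
If $v>r$, then $c\le r<v$.
If $v\le r$, then $v>t(F)=c$.
In both cases $F'\prec F$.
The color $c$ and all colors smaller than $t(F)$ occur in $F'$, so $t(F')\ge t(F)$ and $t(F')>c$.
Hence $R(F')\subseteq R(F)\setminus\{v\}$.
Since $\mathcal F$ is compressed, it contains $F'$.

(ii) By (i), each subset of $F$ that does not contain $R(F)$ lies in an earlier member of $\mathcal F$.
On the other hand, every positive integer $a<t(F)$ either belongs to $F\setminus R(F)$ or has the color of an element of $R(F)$.
So $F\setminus R(F)$ consists of the $k-|R(F)|$ smallest positive integers whose colors do not occur in $R(F)$.
Therefore $F$ is the first member of $\CC^r_k$ that contains $R(F)$.
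\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kalai}]
The complex $\Delta$ is $K_{d+1}$-free, and $h(\Delta)$ is the Hilbert function of its Artinian reduction.
By Corollary~\ref{cor:quotient} with $r=d$, the vector $h(\Delta)$ is a $(d,0)$-sequence, that is, the $f$-vector of a $d$-colorable complex.
Lemmas~\ref{lem:bijection} and~\ref{lem:shelling} with $k=r=d$ give a shellable $d$-colorable complex of dimension $d-1$ with $h$-vector $h(\Delta)$.
It has the same $f$-vector as $\Delta$.
\end{proof}

We also obtain an analogue of Tur\'an's theorem for $h$-vectors.
\begin{corollary}\label{cor:ubt}
Let $\Delta$ be a $(d-1)$-dimensional $K_{r+1}$-free Cohen-Macaulay complex with $n\ge r$ vertices.
Write $n=n_1+\cdots+n_r$, where the parts differ by at most one.
Then, for $0\le i\le d$, the number $h_i(\Delta)$ is at most the coefficient of $t^i$ in
\[
\frac{1}{(1-t)^{r-d}}\prod_{j=1}^r\left(1+(n_j-1)t\right).
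\]
Equality holds for the $(d-1)$-skeleton of the clique complex of the complete multipartite graph $K_{n_1,\ldots,n_r}$.
\end{corollary}
\begin{proof}
By Corollaries~\ref{cor:quotient} and~\ref{cor:sequence}, $h(\Delta)$ counts the elements of a compressed subset of $\M^{r,r-d}$ by degree.
Since $h_1=n-d$, this subset involves only $z_1,\ldots,z_{r-d}$ and $y_1,\ldots,y_{n-r}$.
The displayed series counts all elements of $\M^{r,r-d}$ in these variables.
For the last statement, apply Lemmas~\ref{lem:bijection} and~\ref{lem:shelling} to the members of $\CC^r_d$ contained in $[n]$.
\end{proof}

\section{Proof of Theorem~\ref{thm:numerical} via ranks of boundary maps}
Let $\rho_k(\Delta)$ be the rank over $\kk$ of the simplicial boundary map from the faces of size $k$ to the faces of size $k-1$.
For $k\ge1$ we have
\begin{equation}\label{eq:ranks}
f_{k-1}(\Delta)=\rho_k(\Delta)+\rho_{k+1}(\Delta)+\widetilde\beta_{k-1}(\Delta).
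\end{equation}
To bound $\rho_k(\Delta)$ from below, we realize $\rho_k(\Delta)$ and $f_{k-1}(\Delta)$ as consecutive values of a Hilbert function.
The rescaling of the boundary matrix used for this is familiar from the theory of stresses~\cite{Lee}.

\begin{lemma}\label{lem:rank}
If $\Delta$ is $K_{r+1}$-free and $2\le k\le r$, then $\partial_k^{r,r-k+1}(f_{k-1}(\Delta))\le\rho_k(\Delta)$.
\end{lemma}
\begin{proof}
We may assume that $f_{k-1}(\Delta)>0$.
Take $\theta_1,\ldots,\theta_{k-1}$ in general position.
For a set $\tau$ of $k-1$ vertices, let $[\tau]\ne0$ be the corresponding maximal minor of their coefficient matrix.
For each face $\sigma=\{v_1<\cdots<v_k\}$, define a point $q_\sigma\in\kk^n$ whose $v_i$-th coordinate is $(-1)^i[\sigma\setminus\{v_i\}]$ and whose other coordinates are zero.
The support of $q_\sigma$ is $\sigma$, and every $\theta_j$ vanishes at $q_\sigma$ by Cramer's rule.
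So the homogeneous coordinate ring $B$ of these points is a quotient of $\kk[\Delta]/(\theta_1,\ldots,\theta_{k-1})$.
By Corollary~\ref{cor:quotient}, it suffices to show that
\[
\dim B_k=f_{k-1}(\Delta),\qquad \dim B_{k-1}=\rho_k(\Delta).
\]
The first equality holds because $x_\sigma$ is nonzero at $q_\sigma$ and vanishes at all the other points.

The space $B_{k-1}$ is spanned by squarefree monomials.
Indeed, suppose that a monomial of degree $k-1$ has support $S$ and is divisible by $x_v^2$.
Since $|S|<k-1$, some linear combination of the $\theta_j$ expresses $x_v$ in terms of the variables outside $S$.
This rewrites the monomial as a combination of monomials with larger support.
Thus $\dim B_{k-1}$ is the rank of the matrix $(x_\tau(q_\sigma))$, where $\tau$ ranges over the faces of size $k-1$.
Its entries vanish unless $\tau\subset\sigma$, and for $\tau=\sigma\setminus\{v_i\}$ we have
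\[
x_\tau(q_\sigma)=(-1)^i\,\frac{x_\sigma(q_\sigma)}{[\tau]}.
\]
This is the boundary matrix with its rows and columns multiplied by nonzero scalars, so its rank is $\rho_k(\Delta)$.
\end{proof}

The converse construction is modeled on that of Bj\"orner and Kalai~\cite{BK}, with the first missing color taking the role of their cone vertex.
Split $\CC^r_k$ into
\[
\mathcal U_k=\{F\in\CC^r_k:\min F<t(F)\},\qquad \mathcal L_k=\CC^r_k\setminus\mathcal U_k.
\]
The members of $\mathcal L_k$ are those of index $k$.
For $2\le k\le r$, both families are infinite.

\begin{lemma}\label{lem:matching}
Let $2\le k\le r$.
\begin{itemize}
\item[(i)] The map $F\mapsto F\setminus\{\min F\}$ is an order preserving bijection from $\mathcal U_k$ to $\mathcal L_{k-1}$.
\item[(ii)] Exactly $\partial_k^{r,r-k+1}(N)$ of the first $N$ members of $\CC^r_k$ lie in $\mathcal U_k$.
\end{itemize}
\end{lemma}
\begin{proof}
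(i) If $F\in\mathcal U_k$ and $E=F\setminus\{\min F\}$, then $t(E)=\min F<\min E$, so $E\in\mathcal L_{k-1}$.
Conversely, if $E\in\mathcal L_{k-1}$, then $t(E)\le r$ and $t(E)<\min E$, so $E\cup\{t(E)\}\in\mathcal U_k$.
These two maps are inverse to each other.
Deleting the least element weakly preserves $\prec$ on sets of equal size, so the bijection preserves the order.

(ii) By Lemma~\ref{lem:bijection}, $\mu$ maps the first $N$ members to $\In_k(N)\subseteq\M^{r,r-k+1}_k$.
Moreover, $F\in\mathcal U_k$ if and only if the smallest variable divides $\mu(F)$.
Now apply (\ref{eq:stable}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:numerical}]
Clearly (ii) implies (i).

Suppose that $\Delta$ is as in (i).
By (\ref{eq:ranks}), we have $\rho_k=\rho_k(\Delta)$ for all $k$, and in particular $\rho_1=1$.
The $(d-1)$-skeleton of $\Delta$ is Cohen-Macaulay and has $h$-vector $(h_0,\ldots,h_d)$.
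So $\beta_i=0$ for $i<d-1$ by (\ref{eq:CM}), and $(h_0,\ldots,h_d)$ is an $(r,r-d)$-sequence by Corollary~\ref{cor:quotient}.
Lemma~\ref{lem:rank} gives the remaining inequalities of (iii).

Now assume (iii).
Then $\rho_k\ge0$ for $k>d$.
For $d\le k\le r$, put $\zeta_k=f_{k-1}-\rho_k$, so that
\begin{equation}\label{eq:zeta}
\zeta_k=\rho_{k+1}+\beta_{k-1}\ge\rho_{k+1}\ge0.
\end{equation}
We have $f_{-1}=\rho_1$ and $f_{i-1}=\rho_i+\rho_{i+1}$ for $1\le i<d$.
Hence the sum $h_d=\sum_{i=0}^d(-1)^{d-i}f_{i-1}$ telescopes to $\zeta_d$.

By Lemma~\ref{lem:bijection}, there is a compressed family $\mathcal F_d\subseteq\CC^r_d$ with $h_j$ members of index $j$ for each $j$.
For $d<k\le r$, define
\[
\mathcal F_k=\{\text{the first $\rho_k$ members of }\mathcal U_k\}\cup\{\text{the first $\zeta_k$ members of }\mathcal L_k\}.
\]
Then $|\mathcal F_k|=f_{k-1}$.
For every $k\ge d$, the family $\mathcal F_k\cap\mathcal L_k$ consists of the first $\zeta_k$ members of $\mathcal L_k$.

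We claim that $\mathcal F_k$ is compressed for $k>d$ as well.
Let $F\in\mathcal F_k$, and let $F'\prec F$ have index at most that of $F$.
The only case to check is $F\in\mathcal L_k$ and $F'\in\mathcal U_k$.
Let $\mathcal I$ consist of the first $f_{k-1}$ members of $\CC^r_k$.
By Lemma~\ref{lem:matching}(ii) and the assumption, $|\mathcal I\cap\mathcal U_k|\le\rho_k$, and hence $|\mathcal I\cap\mathcal L_k|\ge\zeta_k$.
So $F\in\mathcal I$, and therefore $F'\in\mathcal I\cap\mathcal U_k\subseteq\mathcal F_k$.

Next we claim that, for $k>d$, every subset $E$ of size $k-1$ of a member $F\in\mathcal F_k$ belongs to $\mathcal F_{k-1}$.
If $F\in\mathcal L_k$, then $R(F)=F$, and by Lemma~\ref{lem:shelling}(i) the set $E$ also lies in a member of $\mathcal F_k\cap\mathcal U_k$.
So we may assume that $F\in\mathcal U_k$.
By Lemma~\ref{lem:matching}(i), the set $E'=F\setminus\{\min F\}$ is among the first $\rho_k$ members of $\mathcal L_{k-1}$.
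Since $\rho_k\le\zeta_{k-1}$ by (\ref{eq:zeta}), it belongs to $\mathcal F_{k-1}$.
Now $E\preceq E'$, the set $E'$ has the largest possible index, and $\mathcal F_{k-1}$ is compressed.
Hence $E\in\mathcal F_{k-1}$.

Let $\Gamma$ be the complex generated by $\mathcal F_d\cup\cdots\cup\mathcal F_r$.
It is $r$-colorable.
By the last claim, its faces of size $k\ge d$ are exactly the members of $\mathcal F_k$, and its $(d-1)$-skeleton is generated by $\mathcal F_d$.
By Lemma~\ref{lem:shelling}, this skeleton is shellable with $h$-vector $(h_0,\ldots,h_d)$.
Thus $f(\Gamma)=f$, the depth of $\kk[\Gamma]$ is at least $d$, and $\widetilde\beta_i(\Gamma)=0$ for $i<d-1$.

Finally, let $d\le k\le r$.
If $\mathcal F_k$ is nonempty, it generates a shellable complex whose last $h$-number is $\zeta_k$.
By (\ref{eq:CM}), the space of $(k-1)$-cycles of $\Gamma$ has dimension $\zeta_k$, and this is also true if $\mathcal F_k$ is empty.
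Hence $\rho_k(\Gamma)=\rho_k$ for all $k\ge d$, and (\ref{eq:ranks}) gives $\widetilde\beta_{k-1}(\Gamma)=\beta_{k-1}$.
This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
We may assume that $\Delta$ has a vertex.
Then $d=\depth\kk[\Delta]$ satisfies $1\le d\le r$, and Theorem~\ref{thm:numerical} provides $\Gamma$.
If $\Delta$ is flag, take $r=\dim\Delta+1$.
\end{proof}

\section{Manifolds and spheres}
\subsection{Manifolds}
Let $\Delta$ be a $(d-1)$-dimensional homology manifold over $\kk$, and put
\[
h'_i=h_i+\binom di\sum_{j=1}^{i-1}(-1)^{i-j-1}\widetilde\beta_{j-1}\quad(i\le d),\qquad
h''_i=h'_i-\binom di\widetilde\beta_{i-1}\quad(i<d).
\]
Let $A$ be an Artinian reduction of $\kk[\Delta]$.
Schenzel~\cite{Sch} proved that $\dim A_i=h'_i$.
Novik and Swartz~\cite{NS} proved that the socle of $A$, the ideal of elements annihilated by $A_1$, has dimension at least $\binom di\widetilde\beta_{i-1}$ in degree $i$.
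Using Corollary~\ref{cor:quotient} in place of Macaulay's theorem sharpens the growth conditions that follow from these facts.

\begin{theorem}\label{thm:manifold}
Let $\Delta$ be a $K_{r+1}$-free homology $(d-1)$-manifold over $\kk$. Then
\[
\partial_{i+1}^{r,r-d}(h'_{i+1})\le h''_i\qquad\text{for } 1\le i<d.
\]
If $\Delta$ is flag, then $(h'_0,\ldots,h'_d)$ is the $f$-vector of a $d$-colorable complex.
\end{theorem}
\begin{proof}
Choose a subspace of dimension $\binom di\widetilde\beta_{i-1}$ in the degree $i$ part of the socle of $A$.
It is an ideal, and the quotient by it has dimensions $h''_i$ and $h'_{i+1}$ in degrees $i$ and $i+1$.
Apply Corollary~\ref{cor:quotient} to this quotient for the first statement, and to $A$ with $r=d$ for the second.
\end{proof}

\subsection{Spheres}
We use the following consequence of the Lefschetz theorem for spheres~\cite{Adi,PP,KX}, which is also the one-color case of~\cite[Theorem 1.1]{Oba}.

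\begin{theorem}\label{thm:lefschetz}
Let $\Delta$ be a homology $(d-1)$-sphere over $\mathbb F_2$, and let $\kk$ have characteristic $2$.
If the coefficients of $\theta_1,\ldots,\theta_{d+1}$ are algebraically independent over $\mathbb F_2$, then the Hilbert function of $\kk[\Delta]/(\theta_1,\ldots,\theta_{d+1})$ is $g(\Delta)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:g}]
Let $A=\kk[\Delta]/(\theta_1,\ldots,\theta_{d+1})$ be as in Theorem~\ref{thm:lefschetz}.
Part (i) is Corollary~\ref{cor:quotient} applied to $A$.

For (ii), we show by induction on $d$ that the Hilbert function of every nonzero graded quotient of $A$ is a $(d-2,0)$-sequence.
If $d=3$, then $A_2=0$ and the claim holds.
Let $d\ge4$, and let $v$ be a vertex.
Since $\Delta$ is flag, the subcomplex induced on $v$ and its neighbors is the cone over $\lk_v\Delta$.
Eliminating $x_v$ by means of $\theta_{d+1}$, we obtain
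\[
A^v\cong\kk[\lk_v\Delta]/(\theta'_1,\ldots,\theta'_d),\qquad
\theta'_i=\sum_{u}\left(p_{i,u}-\frac{p_{i,v}\,p_{d+1,u}}{p_{d+1,v}}\right)x_u,
\]
where $u$ ranges over the neighbors of $v$.
The new coefficients are again algebraically independent, and $\lk_v\Delta$ is a flag homology $(d-2)$-sphere.
So the induction hypothesis applies to $A^v$, and Lemma~\ref{lem:step} with $r=d-2$ and $e=0$ completes the proof.
\end{proof}

For $d\ge4$, the boundary of the $d$-dimensional cross-polytope has $g_1=d-1$ and $g_2=\binom{d-1}2-1$.
A graph with these numbers of vertices and edges contains a clique of size $d-2$.
So the number of colors in Theorem~\ref{thm:g}(ii) cannot be lowered.

\begin{remark}
Theorem~\ref{thm:numerical} is a complete characterization for $K_{r+1}$-free complexes, but for flag complexes its conditions are only necessary.
In particular, we do not settle the stronger conjecture of Constantinescu and Varbaro~\cite{CV} that the $h$-vector of a Cohen-Macaulay flag complex is the $f$-vector of a flag complex.
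The vertex chosen in Lemma~\ref{lem:step} depends on the degree, and the compression that combines the different degrees does not preserve flagness.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Adi} K.~Adiprasito. Combinatorial Lefschetz theorems beyond positivity. arXiv:1812.10454, 2018.
\bibitem{BFS} A.~Bj\"orner, P.~Frankl and R.~Stanley. The number of faces of balanced Cohen-Macaulay complexes and a generalized Macaulay theorem. \emph{Combinatorica}, 7:23--34, 1987.
\bibitem{BK} A.~Bj\"orner and G.~Kalai. An extended Euler-Poincar\'e theorem. \emph{Acta Math.}, 161:279--303, 1988.
\bibitem{BN} J.~Browder and I.~Novik. Face numbers of generalized balanced Cohen-Macaulay complexes. \emph{Combinatorica}, 31, 2011.
\bibitem{CCV} G.~Caviglia, A.~Constantinescu and M.~Varbaro. On a conjecture by Kalai. \emph{Israel J. Math.}, 204:469--475, 2014.
\bibitem{CN} K.~F.~E.~Chong and E.~Nevo. Flag complexes and homology. \emph{J. Combin. Theory Ser. A}, 182:105466, 2021.
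\bibitem{CV} A.~Constantinescu and M.~Varbaro. On the $h$-vectors of Cohen-Macaulay flag complexes. \emph{Math. Scand.}, 112:86--111, 2013.
\bibitem{Eck} J.~Eckhoff. Intersection properties of boxes. Part I: An upper-bound theorem. \emph{Israel J. Math.}, 62:283--301, 1988.
\bibitem{FFK} P.~Frankl, Z.~F\"uredi and G.~Kalai. Shadows of colored complexes. \emph{Math. Scand.}, 63:169--178, 1988.
\bibitem{Fro} A.~Frohmader. Face vectors of flag complexes. \emph{Israel J. Math.}, 164:153--164, 2008.
\bibitem{JM} M.~Juhnke-Kubitzke and S.~Murai. Balanced generalized lower bound inequality for simplicial polytopes. \emph{Selecta Math. (N.S.)}, 24:1677--1689, 2018.
\bibitem{KX} K.~Karu and E.~Xiao. On the anisotropy theorem of Papadakis and Petrotou. \emph{Algebr. Comb.}, 6:1313--1330, 2023.
\bibitem{Lee} C.~W.~Lee. P.L.-spheres, convex polytopes, and stress. \emph{Discrete Comput. Geom.}, 15:389--421, 1996.
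\bibitem{MP} J.~Mermin and I.~Peeva. Lexifying ideals. \emph{Math. Res. Lett.}, 13:409--422, 2006.
\bibitem{NS} I.~Novik and E.~Swartz. Socles of Buchsbaum modules, complexes and posets. \emph{Adv. Math.}, 222:2059--2084, 2009.
\bibitem{Oba} R.~Oba. Multigraded strong Lefschetz property for balanced simplicial complexes. arXiv:2408.17110, 2024.
\bibitem{PP} S.~A.~Papadakis and V.~Petrotou. The characteristic 2 anisotropicity of simplicial spheres. arXiv:2012.09815, 2020.
\bibitem{Sch} P.~Schenzel. On the number of faces of simplicial complexes and the purity of Frobenius. \emph{Math. Z.}, 178:125--142, 1981.
\bibitem{Smi} D.~E.~Smith. On the Cohen-Macaulay property in commutative algebra and simplicial topology. \emph{Pacific J. Math.}, 141:165--196, 1990.
\bibitem{Sta79} R.~P.~Stanley. Balanced Cohen-Macaulay complexes. \emph{Trans. Amer. Math. Soc.}, 249:139--157, 1979.
\bibitem{Sta-book} R.~P.~Stanley. \emph{Combinatorics and Commutative Algebra}. Second edition, Birkh\"auser, 1996.
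\end{thebibliography}

\end{document}
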